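\documentclass[a4paper]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,paralist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prp}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\K}{\mathsf K}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}
\title{Collapsibility, products, and the evasiveness of digraph properties}
\author{Claude}
\date{Autonomous unpublished manuscript}
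\maketitle

\begin{abstract}
We show that Karp's evasiveness conjecture fails for directed graphs: for infinitely many $n$, some nontrivial monotone property of loopless digraphs on $n$ vertices can be decided without asking about all $n(n-1)$ arcs. The proof rests on a quantitative form of Oliver's construction of contractible complexes with a group action. Products with cubes then convert an invariant collapsible complex into a decision tree. The conjecture for undirected graphs is not settled here.
\end{abstract}

\paragraph*{\large Evasiveness}\hspace{-3mm} asks whether an algorithm has to read all of its input. A \emph{digraph property} is a set of loopless digraphs on $[n]$ that is invariant under relabeling. It is \emph{monotone} if it is closed under deleting arcs, and \emph{nontrivial} if it contains some digraphs but not all. It is \emph{evasive} if every adaptive algorithm that decides membership by asking about single arcs must, in the worst case, ask about all of them. The Aanderaa--Karp--Rosenberg conjecture states that all nontrivial monotone properties of graphs and of digraphs are evasive \cite{BEL,KSS,BMZ}.

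Kahn, Saks and Sturtevant \cite{KSS} observed that a non-evasive monotone property is a collapsible complex. They deduced the conjecture, for graphs and digraphs, when $n$ is a prime power. Yao \cite{Yao} proved the bipartite version. For general $n$ there are quadratic lower bounds \cite{RV}, among them King's bound $n^2/2-o(n^2)$ for digraphs \cite{King}, and results for special classes of properties \cite{BBKN}; see \cite{SW} for a recent account. We disprove the directed version.

\begin{main}[Theorem~\ref{thm:final}]\label{main:karp}
For infinitely many $n$ there is a nontrivial monotone property of loopless digraphs on $n$ vertices that is not evasive.
\end{main}

Oliver and Lutz found acyclic and contractible vertex-transitive complexes other than simplices \cite{KSS,Lutz}. The general evasiveness conjecture \cite{KSS} predicts that there are no non-evasive ones. Since the symmetric group is transitive on arcs, we obtain:

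\begin{maincor}
There are non-evasive vertex-transitive simplicial complexes that are not simplices.
\end{maincor}

Our point of departure is the work of Adiprasito and Benedetti \cite{AB}. They proved that products with cubes turn contractible complexes into collapsible ones, and showed by example that a product can also create non-evasiveness. A digraph has no spare variables for such a product, but it contains many intervals: the states $u\to v$, $v\to u$ and $u\leftrightarrow v$ of a pair are the faces of one.

We begin with the property ``the non-adjacent pairs form a connected graph''. Over each connected graph it consists of a full cube of orientations. Over certain long and thin graphs, studied in Section~1, we replace this cube by a subcomplex. Section~2 constructs these subcomplexes abstractly, so that the total space is collapsible. As there are only $2^{n(n-1)}$ digraphs, each step needs a size bound. Section~3 embeds the subcomplexes and gives the algorithm. The values of $n$ are enormous, and only one question is saved.

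\paragraph*{\large Notation.}
Fix a large integer $a$ and let $w$ be sufficiently large in terms of $a$. Let $m$ be a product of $5a$ distinct primes in $[w/2,w]$, and put
\[n=m^a,\qquad k=m^2,\qquad \ell_0=k^5,\qquad \kappa=n^{1/10000},\qquad G=S_n .\]
Then $n$ is odd, $w^{4a}\le m$, and $\ell_0$ divides $n$. Exponents in bounds $k^{O(1)}$ are absolute, and $a$ is chosen so that all these bounds are below $\kappa$. A number is \emph{small} if it is at most $\exp(nk^{O(1)})$.

For $d\mid n$, write $[n]$ as $n/d$ \emph{columns} $[d]$; the \emph{diagonal} $S_d\le G$ acts on all columns simultaneously. A subgroup of $G$ is \emph{$2$-closed} if it contains every permutation that preserves its orbits on $[n]^2$. It is \emph{isotypic} if its orbits on $[n]$ are isomorphic. Let $\cE$ be the family of elementary abelian subgroups of $G$ that act freely on $[n]$, including $1$. A subgroup is \emph{bad} if it has a normal subgroup of prime power order that is not in $\cE$. Let $\cG$ be the class of groups $K$ with a series $P\trianglelefteq H\trianglelefteq K$ in which $P$ and $K/H$ have prime power order and $H/P$ is cyclic.

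To \emph{toggle} an element is to add or remove it. We often use that a set of cells can be collapsed away if it has a filtration each of whose pieces is closed under toggling one element. The reverse of an arc $e$ is $\bar e$. To \emph{skip} an arc is to finish by asking about all other arcs.

\section{Connected graphs with few non-cut vertices}

Let $\cC=\cC_n$ be the set of connected graphs on $[n]$. For $Z\in\cC$, let $L(Z)$ be the set of its non-cut vertices, which grows with $Z$, and let $h(Z)$ be its cycle rank. Put
\[\cS_\ell=\{Z\in\cC:|L(Z)|\le \ell\},\qquad \cB=\cC\setminus\cS_{\ell_0},\qquad \cU=\cC\setminus\{\text{Hamiltonian paths with end }1\}.\]

\subsection{Long and thin graphs}

The \emph{torso} of $Z$ on a vertex set $T$ joins two vertices of $T$ if some path of $Z$ connects them and has no inner vertex in $T$.

\begin{lemma}\label{lem:basic}
Let $Z\in\cS_\ell$.
\begin{compactenum}[\rm(a)]
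\item Degrees and block sizes of $Z$ are at most $\ell$, and $h(Z)\le\ell^2$.
\item Torsos of $Z$ have at most $\ell$ non-cut vertices, and orbits of $\operatorname{Aut}Z$ have at most $\ell$ points.
\item At most $n\ell^2$ pairs $f$ satisfy $Z+f\in\cS_\ell$. For any two of them, $Z+f+f'\in\cS_{3\ell}$.
\end{compactenum}
\end{lemma}

\begin{proof}
Leaves of spanning trees are non-cut. Hence at most $\ell$ vertices lie at a given distance from a given vertex. The block sizes $b_i$ satisfy $\sum(b_i-1)=n-1$ and $\sum b_i\ge 2n-\ell$, so $\sum(b_i-2)\le \ell-2$. This gives (a) and the first part of (c). A vertex that cuts $Z+f$ and $Z+f'$, but not $Z+f+f'$, is a branch point of every spanning tree of $Z$. There are at most $\ell$ such vertices.

If $v\in T$ cuts $Z$ but not the torso, then $v$ is the only neighbor of some component of $Z-T$, and this component meets $L(Z)$. This bounds the non-cut vertices of the torso. The torso on an orbit is vertex-transitive, so it has no cut vertex.
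\end{proof}

\begin{lemma}\label{lem:comb}
For $P\in\cE$ there is a graph $Z_P$ with the following property. Every $P$-invariant $Z\in\cS_\ell$ is joined to $Z_P$ by a sequence $\gamma(Z)$ of at most $2n^2$ invariant connected graphs, in which consecutive members have union in $\cS_{\ell+2|P|}$. If $P=1$ and $Z\subset Z'\in\cS_\ell$, then $\gamma(Z)$ and $\gamma(Z')$ can be traversed, advancing in one of them at a time, so that the three graphs of each step have union in $\cS_{\ell+2}$.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_r$ represent the orbits of $P$. At stage $i$ our graph consists of the torso of $Z$ on $Pv_{i+1}\cup\dots\cup Pv_r$, together with the $P$-translates of a tail $v_1\cdots v_iu$, where $u$ is in the torso. Slide $u$ along a simple path of the torso to $v_{i+1}$. Then pass to the next torso, taking as the new $u$ a neighbor of the component of $v_{i+1}$ in the old torso restricted to $Pv_{i+1}$. At the end, complete the graph on $Pv_r$. By Lemma~\ref{lem:basic}(b), consecutive unions have at most $\ell$ non-cut vertices outside $Pv_1\cup Pv_{i+1}$.

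For the last claim, the two sliding vertices start each stage at equal or adjacent vertices of the torso of $Z'$. So they can be kept in a common block of that torso. Attaching the tail to several vertices of one block destroys no cut vertex.
\end{proof}

\begin{lemma}\label{lem:match}
The set $\cU$ is non-evasive for questions about pairs. For $\ell\ge3$, the set $\cU\cap\cS_\ell$ has an acyclic matching whose unmatched graphs have $h=\ell-2$. This matching respects a partition into classes, each of which uses $O(\ell^2)$ toggled pairs. The classes have a strictly monotone rank function with $O(n\ell^2)$ values.
\end{lemma}

\begin{proof}
Ask all pairs at vertex $1$. If it has two neighbors, skip the pair between them; if it has none, stop. If it has one neighbor, discard $1$ and continue with that neighbor. If only one pair is left, the graph is not in $\cU$.

Say that $u$ is an ancestor of $v$ if all paths from $1$ to $v$ contain $u$. This defines a rooted tree, and our classes consist of the graphs with a given tree. The leaves of the tree form $L(Z)\setminus\{1\}$. If deleting edges changes the tree, then either the set of leaves shrinks or the sum of their depths grows. This gives the rank function.

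A vertex with at least two children is adjacent to at least two of them. Toggling the first pair of such neighbors preserves the tree. Use this toggle at the first branching vertex other than $1$. If only $1$ branches and it has fewer than $\ell$ children, use it at $1$. Otherwise $1$ has $\ell$ children and is a cut vertex. Consider the block containing $1$ and its first child. If two children lie outside it, toggle the first pair of neighbors of $1$ outside it. If not, the block is an arbitrary $2$-connected graph on $\ell$ vertices.

It remains to match the $2$-connected graphs $B$ on $j$ vertices, leaving only graphs with $2j-3$ edges; compare \cite{BBLSW,Sha}. Count an edge as $2$-connected, and let $v$ be the last vertex. If $B-v$ has a cut vertex, toggle the edge from $v$ to the first one. If $B-v$ is matched by induction, use the same toggle. Otherwise the neighborhood of $v$ is any set of size at least two, and toggling the edge from $v$ to the first vertex leaves only $\deg v=2$.
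\end{proof}

\subsection{Fixed points}

Let $K\le G$, and let $\cF\subset\cC$ be convex under inclusion. The $K$-invariant members of $\cF$ span a complex $\cF^K$ whose differential adds one orbit of edges. We grade it by
\[h_K(Z)=\#\{\text{edge orbits}\}-\#\{\text{vertex orbits}\}+1\ge0 .\]
Let $x_n(K)$ be the Euler characteristic of $\cC_n^K$. Homology may have any coefficients.

Given a nonempty vertex set $T$, let $T_i$ be the set of vertices at distance $i$ from $T$ in $Z$. Call $Z$ \emph{taut} if, for every $i$, each component of $Z[T_0\cup\dots\cup T_i]$ has at most one neighbor outside.

\begin{lemma}\label{lem:taut}
Taut graphs satisfy $|L(Z)\setminus T|\le1$. If $T$ is $K$-invariant and $\cF$ is defined by a condition on $L(Z)\setminus T$, then the non-taut graphs span an acyclic subcomplex of $\cF^K$.
\end{lemma}

\begin{proof}
In a taut graph, each vertex outside $T$ is the only neighbor of a component of the earlier layers. It is a cut vertex unless that component contains all other vertices. Connected spanning subgraphs of taut graphs are taut. Now let $i$ be the first index at which some component has two neighbors $u,v$. Toggling the orbit of $uv$ does not affect connectivity or $L(Z)\setminus T$: the vertices of $T_1,\dots,T_i$ remain cut vertices, and $u,v$ are joined through $T_0\cup\dots\cup T_i$. Group the graphs by their edges meeting this set.
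\end{proof}

The next proposition restates results on partition complexes, cf.\ \cite{ADL,ABr}.

\begin{prp}\label{prp:fix}
If $K$ is bad or not isotypic, then $\cC_n^K$ is acyclic. If $K$ has $r$ isomorphic orbits, each with $e$ points and $c$ automorphisms, then $\cC_n^K$ has the homology of $(r-1)!\,c^{r-1}$ copies of $\cC_e^K$.
\end{prp}

\begin{proof}
Let $T$ be a smallest orbit. An invariant taut graph has equivariant surjections $T_i\to T_{i+1}$, which must be bijections. So it consists of a connected invariant graph on the last layer and of matchings between consecutive layers. This proves everything except the claim for bad groups, which we may now assume to be transitive.

Let $P\trianglelefteq K$ be a $p$-group that is not elementary abelian or does not act freely. In the first case let $N$ be its Frattini subgroup. In the second, let $N$ be the normal closure of a point stabilizer $P_v$. Then $N\not\le K_v$, and $N$ lies in every maximal subgroup $M\ge K_v$. (In the second case, $M\cap P$ is normal in $K$.) So for $g\in N\setminus K_v$, the orbit of $\{v,gv\}$ never affects connectivity.
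\end{proof}

For $e\mid n$ put $\beta(e)=\sum_{je\le \ell_0}(-1)^j\binom{n/e}{j}$. This is the character of $\sum_{i\le\ell_0}(-1)^i\Lambda^i\mathbb Q[\Z/n]$ at an element of order $e$.

\begin{prp}\label{prp:bulk}
If $K$ is bad or not isotypic, then $\cB^K$ is acyclic. If $K\ne1$ is isotypic with orbit size $e$, then $\cB^K$ has Euler characteristic $\beta(e)x_n(K)$. For $P\in\cE$, the homology of $\cB^P$ lies in $h_P\ge k^4-2$, and that of $\cC^P$ lies in $h_P\le k^2$.
\end{prp}

\begin{proof}
For an invariant set $L$ with $|L|\ge2$, call $\{Z:L(Z)=L\}^K$ the \emph{stratum} of $L$. Let $O$ be an orbit disjoint from $L$. By Lemma~\ref{lem:taut} with $T=O$, the stratum of $L\cup O$ has the homology of the stratum of $L$, shifted up by one. So all strata have the same homology up to shift. If $K$ has no fixed point, the same lemma shows that the stratum of one orbit has the homology of $\cC^K$. All claims for such $K$ follow, since $|P|\le k$. For $P=1$, the stratum of two points consists of paths and lies in $h=0$.

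Finally, let $K\neq1$ fix a point $s$. The part of $\cB^K$ with $|L\setminus\{s\}|>\ell_0$ is acyclic. If any stratum remains, then $[n]\setminus\{s\}$ has an invariant subset of size $\ell_0$. As $\gcd(\ell_0,n-1)=1$, there is a second fixed point $s'$, or there are orbits with $2\le|O|<|O'|$. The stratum of $\{s,s'\}$, respectively of $O$, is then empty, the latter by Lemma~\ref{lem:basic}(b). So all strata are acyclic.
\end{proof}

\section{An invariant collapsible diagram}

\subsection{Diagrams and deformations}

A \emph{diagram} $X$ is a functor $Z\mapsto X_Z$ from $(\cC,\subset)$ to finite simplicial sets. It is \emph{supported} on $\cS_\ell$ if $X_Z$ is a point for $Z\notin\cS_\ell$. For an upward closed $\cF$, let $\pt_\cF$ be a point over $\cF$ and empty elsewhere. A \emph{cell} is a nondegenerate simplex of some $X_Z$; sizes count the cells over the support. A simplex $x\in X_Z$ has \emph{degree} $\dim x-h(Z)$. Its \emph{facets} are its faces $d_ix$, in the \emph{vertical slots} $i$, and its images in $X_{Z+f}$, in the \emph{horizontal slots} $f\notin Z$.

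Gluing the products $(\text{simplex on the non-edges of }Z)\times|X_Z|$ gives a space $\Delta(X)$. If $X$ is a $G$-diagram, this is a finite $G$-CW complex. The space $\Delta(X)^K$ arises in the same way from the fixed diagram $X^K$, with invariant graphs, edge orbits and $h_K$ in place of graphs, edges and $h$. The cells of $X^K$ compute its reduced homology up to a shift. We write $H_*(X^K)$ for this homology, graded by degree.

An \emph{elementary expansion} adds two cells, one of which is a facet of the other in exactly one slot. If that slot is horizontal, we call it the \emph{direction} of the move. The inverse move is an \emph{elementary collapse}. A \emph{deformation} is a sequence of moves.

\begin{definition}
A \emph{stage} is a family of deformations, called \emph{threads}, such that no cell added or removed by one thread is an iterated facet of a cell added or removed by another. Thus threads can be interleaved at will. A deformation is \emph{economical} if its length is small, its cells have dimension $k^{O(1)}$, and it consists, in some order, of
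\begin{compactitem}[$\circ$]
\item at most $nk^{O(1)}$ stages whose threads use $k^{O(1)}$ directions each, and
\item $O(1)$ stages whose threads change direction at most $n^2k^{O(1)}$ times each.
\end{compactitem}
\end{definition}

\subsection{Making the diagram acyclic}

We follow the scheme of Oliver \cite{Oliver}: first correct Euler characteristics, then treat $p$-subgroups from the top down. His theorem states that a finite group acts without fixed points on a finite contractible complex if and only if it is not in $\cG$.

\begin{prp}\label{prp:euler}
There is a small $G$-diagram $X\supset\pt_\cB$, supported on $\cS_{2k^6}$, such that $X^K$ is acyclic for bad $K$ and has Euler characteristic $0$ for $1\ne K\in\cG$. The added cells have dimension at most $k^2+1$, and their stabilizers are $2$-closed subgroups of conjugates of diagonal groups $S_d$ with $d\le k$. In $X^P$, for $P\in\cE$, they have degree at most $-2k^3$.
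\end{prp}

\begin{proof}
Let $K\in\cG$ be isotypic and not bad, with orbit size $e$. We may take $P$ to be a Sylow subgroup of $H$, so $P\trianglelefteq K$ and $|P|\le w^a$. Write $H=P\rtimes C$. The centralizer of $P$ in $C$ is cyclic and normal in $K$, so its order divides $m$. Its index in $C$ is at most $|P|$. Hence $e\le\gcd(n,|K|)\le mw^{3a}$.

For $d,e\mid n$, let $u_d(e)$ be $n/d$ if $e\mid d$, and $0$ otherwise. These permutation characters span the rational representation ring of $\Z/n$, and those with $d\le k$ span an ideal. For a prime $p\mid n$, this ideal contains $n/p^a$ times the indicator function of ``the $p'$-part of $e$ is at most $mw^{3a}$'', by inclusion--exclusion among the $u_{p^ad'}$. The numbers $n/p^a$ have no common factor. So there are small integers $b_d$, $d\le k$, with $\sum b_du_d(e)=\beta(e)$ whenever $e\le mw^{3a}$.

Let $K$ be isotypic with $e\mid d$, and put $r=n/e$, $r'=d/e$. The cosets $gS_d$ fixed by $K$ number $r!\,c^r/(r'!\,c^{r'})$. By Proposition~\ref{prp:fix},
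\begin{equation}\label{eq:ind}
\sum_{gS_d\ \text{fixed by}\ K}x_d(g^{-1}Kg)=u_d(e)\,x_n(K).
\end{equation}
The sum is zero if $e\nmid d$ or if $K$ is not isotypic.

Let $Z_d$ consist of a complete graph on the first column, the $d$ paths through corresponding points of all columns, and cliques on the first $\ell_0+3$ vertices of each path. It is $S_d$-invariant, lies in $\cB\cap\cS_{2k^6}$, and has $h_P\ge3k^3$ for $P\le S_d$ in $\cE$. Let $B_d$ be the barycentric subdivision of the complex of complements of connected graphs on $[d]$. Wedge a single or double suspension of $B_d$ to the point over $Z_d$, map it to the point of $\pt_\cB$ over larger graphs, and induce from $S_d$ to $G$. As $d$ is odd, this changes the Euler characteristic of $X^K$ by \eqref{eq:ind}, with a sign that depends only on $d$ and the number of suspensions. Use $|b_d|$ copies of the appropriate sign. Propositions~\ref{prp:fix} and~\ref{prp:bulk} give the claims.
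\end{proof}

\paragraph*{Three algebraic lemmas.} For a family $\cF$ of subgroups, a chain complex is \emph{$\cF$-finite} if it is $\Z G$-homotopy equivalent to a bounded complex of finitely generated permutation modules with stabilizers in $\cF$. The first lemma uses subgroup complexes in the manner of Webb \cite{Webb}, and an induction theorem that goes back to Dress \cite{Dress}.

\begin{lemma}\label{lem:finite}
Let $\Delta$ be a finite $G$-CW complex with $\Delta^K$ acyclic for bad $K$, and $\tilde\chi(\Delta^K)=0$ for $1\ne K\in\cG$. Then its reduced chain complex $C$ is $\cE$-finite.
\end{lemma}

\begin{proof}
Recall that if all fixed sets of a complex are acyclic, then its reduced chain complex is equivariantly contractible \cite{Bredon}. Let $\mathcal T$ be the bounded homotopy category of summands of permutation modules with stabilizers in $\cE$. It is closed under retracts \cite{BS}.

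For $K\le G$, let $\mathrm{St}(K)$ be the reduced chain complex of the poset of bad subgroups of $K$. A $p$-subgroup $P\notin\cE$ of $K$ has contractible fixed poset, through $N\le NP\ge P$. If a Sylow subgroup of $K$ is not in $\cE$, the union of these fixed posets, over its subgroups $P\notin \cE$, has all fixed sets acyclic and can be divided out. So $\mathrm{St}(K)$ is $\cE$-finite over every Sylow subgroup. By transfer, $\operatorname{Ind}_K^G\mathrm{St}(K)\in\mathcal T$. Define a homomorphism from the Burnside ring to $K_0(\mathcal T)$ by $\Theta(G/K)=-[\operatorname{Ind}_K^G\mathrm{St}(K)]$.

Consider the complex with basis $(c,N_0<\dots<N_j)$, $j\ge-1$, where the $N_i$ are bad and $c$ is a cell, possibly empty, fixed by all of them. For a nonempty chain, all fixed sets of $\Delta^{N_j}$ under subgroups of the normalizer of the chain are acyclic. So filtering by chains shows that this complex is equivalent to a shift of $C$. Filtering by cells shows that $C\in\mathcal T$ and $[C]=\Theta(\chi)$, where $\chi$ is the reduced Burnside class of $\Delta$. The same argument gives $[C\otimes\Z[G/H]]=\Theta(\chi\cdot G/H)$.

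For $K\notin\cG$, the reduced chain complex of Oliver's contractible $K$-complex is split exact. Indeed, by Smith theory it splits $p$-locally over each Sylow $p$-subgroup. By induction, in the Grothendieck ring of permutation modules, $\Z$ equals an integer combination $z$ of modules $\Z[G/H]$ with $H\in\cG$. Thus $[C]=\Theta(\chi z)$. All marks of $\chi z$ at nontrivial subgroups vanish, so $[C]$ is a multiple of $[\Z G]$. Now add contractible complexes to make all terms but one permutation modules. The remaining term is stably such a module, with stabilizers in $\cE$.
\end{proof}

For a $p$-group $P\ne1$ put $W=N_G(P)/P$. The \emph{Brauer quotient} is the additive functor $\Z[A]\mapsto\F_p[A^P]$ on permutation modules. If $P$ is maximal in $\cF$, it sends those with stabilizers in $\cF$ to based free $\F_pW$-modules.

\begin{lemma}\label{lem:cancel}
Let $P\neq1$ be maximal in $\cF\subset\cE$. Suppose a bounded complex of permutation modules with stabilizers in $\cF$ has an acyclic Brauer quotient with trivial torsion in $K_1(\F_pW)/\pm1$. Then it is $\cF'$-finite, where $\cF'$ omits the conjugates of $P$.
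\end{lemma}

\begin{proof}
After stabilizations and elementary changes of basis, which lift, the Brauer quotient is a sum of identity maps \cite{Milnor}. An endomorphism of $\Z[G/P]$ that induces the identity has the form $1-\phi\psi$, where $\phi\psi$ factors through a permutation module $F$ with stabilizers in $\cF'$. Add the contractible complex $F\to F$. Since $\operatorname{diag}(1-\phi\psi,1)$ is equivalent to $\operatorname{diag}(1,1-\psi\phi)$, we can cancel the two copies of $\Z[G/P]$. Repeat.
\end{proof}

\begin{lemma}\label{lem:basis}
Suppose a free $\Z G$-module $M$ is given, as an abelian group with $G$-action, by a presentation of small bit length. Then $M$ has a $\Z G$-basis of small bit length.
\end{lemma}

\begin{proof}
The Specht lattices give an order $\Lambda=\prod\mathrm{Mat}_{d_i}(\Z)$ with $n!\,\Lambda\subset\Z G\subset\Lambda$, whose matrix units have bit length polynomial in $n!$. Integer linear algebra takes polynomial time \cite{KB}. So from $\Z$-bases of the lattices $e_{11}\Lambda M$ we get a $\Lambda$-basis $v$ of $\Lambda M$ of small bit length. Any $\Z G$-basis equals $uv$ with $u\in\prod\mathrm{GL}_{rd_i}(\Z)$, where $r$ is the rank of $M$. Modulo $n!$, each factor of $u$ is a sign matrix times $O((rd_i)^2)$ elementary matrices. Lift these to get an invertible $u'\equiv u$ of small bit length. Then $u'u^{-1}\in\mathrm{GL}_r(\Z G)$, so $u'v$ is a basis.
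\end{proof}

\paragraph*{The inductive step.} Let $P\in\cE$ and $W=N_G(P)/P$. Let $X\supset\pt_\cB$ be small and supported on $\cS_\ell$, $\ell\le3k^6$. Assume that the cells of $X^P$ outside $\pt_\cB$ have degree at most $D$, where $-2k^3\le D\le-k^3$. Let $EW$ be the contractible simplicial set of tuples in $W$. Over $\cS_\ell$, add to $X^P$ all cells of degree at most $D$ of the joins $X^P_Z*EW$, and call the result $X'$. Call the missing cells of degree $D+1$ \emph{holes}.

The full joins are contractible. So by Proposition~\ref{prp:bulk}, the diagram they form has no homology in degrees at most $D+1$. By the same proposition, $X'$ has none above $D$. Hence the homology of $X'$, with any coefficients, is concentrated in degree $D$. The group $M=H_D(X')$ is generated by the boundaries of the holes, with relations given by the missing cells of degree $D+2$.

An \emph{inflation} $\mu Z$ of an invariant graph $Z$ adds cliques on the $P$-translates of a connected set of $k^3$ vertices. It creates at most $|P|k^3$ non-cut vertices, and $h_P(\mu Z)+D\ge2$.

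\begin{lemma}\label{lem:wire}
Let $z\in M$ be a combination of holes of small bit length. After a small number of elementary expansions in degrees $D$ and $D+1$ over $\cS_{\ell+3k^4}$, one can attach a cell of degree $D+1$ whose boundary represents $z$.
\end{lemma}

\begin{proof}
A \emph{copy} of a simplex $\xi$, degenerate or not, is a new cell $u$ with the same facets. If $\xi$ has degree $D$, the \emph{value} of $u$ is the class of $u-\xi$. We may also attach a copy of a simplex $\eta$ of degree $D+1$ with some of its facets replaced by copies. If exactly one of those is new, this is an expansion.

Taking for $\eta$ a hole, we get a copy whose value is its boundary, up to sign. Taking $\eta$ in the diagram, we move a value from one facet of $\eta$ to another. Degenerate $\eta$ let us move values to larger graphs, and from a simplex to the constant simplices at its vertices. Where $h_P+D\ge1$ the spaces $X'_Z$ are connected, so values pass between all constant simplices, and also from $Z+f$ down to $Z$. Using Lemma~\ref{lem:comb}, with all graphs inflated, we bring all values to one constant simplex over $\mu Z_P$. There a constant $\eta$ with two or three replaced facets forms negatives and sums. Repeated doubling gives a copy with value $z$. Finally attach a constant $\eta$ with its first facet replaced by this copy.
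\end{proof}

A $W$-free extension of $X^P$ induces an extension of the $G$-diagram $X$. Namely, for $Z$ in the support, attach to $X_Z$ the new cells over the largest $P$-invariant subgraph of $Z$, if that is connected, and induce from $N_G(P)$ to $G$. The new stabilizers are conjugate to subgroups of $P$. For $P'\le P$ we have $h_{P'}\ge h_P-k$, as one sees by lifting a spanning tree of $Z/P$. So the degree assumption holds afterwards with $D+k+1$ for those subgroups.

\begin{prp}\label{prp:acyclic}
One such step for each conjugacy class in $\cE$, ending with $P=1$, extends the diagram of Proposition~\ref{prp:euler} to a small acyclic $G$-diagram $X$ supported on $\cS_{3k^6}$.
\end{prp}

\begin{proof}
There are $5a^2+1$ classes, so sizes, $\ell$ and $D$ stay in range. We maintain that the reduced chain complex of $\Delta(X)$ is $\cF$-finite, where $\cF$ consists of the classes not yet treated. Initially this is Lemma~\ref{lem:finite}.

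Let $P\ne1$ be maximal in $\cF$, and add the cells of $X'$. The Brauer quotient of an $\cF$-finite model is a bounded free $\F_pW$-complex whose only homology is $M/pM$. As $\F_pW$ is self-injective and finite, $M/pM$ is free. We may assume it is nonzero, by adding a $W$-orbit of spheres of degree $D$. Since $K_1(\F_pW)$ is generated by units, there is a basis of $M/pM$ for which the torsion is trivial. Apply Lemma~\ref{lem:wire} to each basis element, with coefficients below $p$, and take free $W$-orbits. Expansions contribute no torsion, so Lemma~\ref{lem:cancel} applies.

For $P=1$ we have a bounded free $\Z G$-complex with homology in one degree for all coefficients. So $M$ is stably free, and it is free by Jacobinski's cancellation theorem \cite[\S51]{CR}, since $\mathbb QG$ is a product of matrix rings over $\mathbb Q$. Apply Lemma~\ref{lem:wire} to the basis from Lemma~\ref{lem:basis}.
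\end{proof}

\subsection{From acyclic to collapsible}

From now on, $\cS=\cS_{20k^6}$. The next result is an effective form of the theorems of Hurewicz and Whitehead. It ignores the group action.

\begin{prp}\label{prp:deform}
The diagram $X$ has an economical deformation to $\pt_\cU$ over $\cS$.
\end{prp}

\begin{proof}
Let $D$ be the degree used in the last step, and put $\delta(Z)=h(Z)+D$.

\smallskip\noindent\emph{Step 1: Reduction to two degrees.}
Apply Lemma~\ref{lem:match} with $\ell=\ell_0$. Obtain $\cU'$ from $\cU$ by removing the matched pairs whose smaller member has $\delta<0$. It is upward closed and contains $\cB$ and all graphs with $\delta>0$. Its other members have $\delta=0$.

Define a subdiagram $A$ that is empty outside $\cU'$. Where the last step formed a join and $\delta\ge1$, let $A_Z$ consist of all simplices of dimension below $\delta$ and the simplices of the join of dimension $\delta$ that end in the vertex $1\in EG$. Toggling this last vertex collapses $A_Z$ to a point. For the other $Z\in\cB$, let $A_Z$ be the point of $\pt_\cB$. For the other $Z\in\cU'$, let it be the vertex $1$.

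The mapping cylinder of $X\to X/A$ collapses vertically both to $X/A$ and, through the cone on $A$, to $X$. So we may pass to $X/A$. Then expand its base points $\pt_{\cU'}$ to $\pt_\cU$ along the matching. This takes $nk^{O(1)}$ stages, with the classes as threads.

Apart from base points, there are now only \emph{generators}, of degree $D$, and \emph{relations}, of degree $D+1$. All facets of a generator are constant at the base point, which we write as $0$. A relation is given by its facets $[x_0,x_1,\dots;f{:}\,x_f,\dots]$, each a generator or $0$. Omitted entries are $0$. As $X$ and $\pt_\cU$ are acyclic, the boundary matrix is unimodular.

\smallskip\noindent\emph{Step 2: A calculus.}
Adding a generator with a relation in which it occurs once is an expansion, which we call a \emph{definition}. A simplex of degree $D+2$ is a symmetric array of generators and zeros, indexed by pairs of distinct slots, whose rows are relations. The \emph{degenerate} relations, with one entry repeated in adjacent vertical slots and zeros elsewhere, are always present. If all rows of an array but one are present, an expansion \emph{derives} that row. We may then collapse another nondegenerate row that occurs nowhere else; this is an \emph{exchange}. We need four rules.

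(R1) If $r,r'$ differ only in the slot $f$, with entries $x,x'$, then there is an array with rows $r'$, $r$, $[x',x]$ and otherwise degenerate rows. It is obtained by changing one entry of $s_0r$.

(R2) Let $\delta(Z)\ge2$, and read $[x,y]$ as $x=y$. Then sums and negatives can be defined, the laws of an abelian group can be derived, and equals can be substituted. A relation without horizontal entries and the equation $\sum(-1)^ix_i=0$ can be derived from each other. This is Kan's construction of homotopy groups and his homotopy addition theorem \cite{Kan}. Each instance takes at most $\exp(\delta^{O(1)})$ horn fillings, and these are vertical expansions.

(R3) For $\delta(Z)\ge2$, the vertical entries of any relation $r$ can be replaced by others with the same alternating sum, giving $r'$. Suppose first that $x_0$ is kept. Take $r,r'$ as rows $0,1$, with degenerate horizontal rows. For $i\ge2$, define the entry $(i,i+1)$ by row $i$, and let the remaining entries be $0$. The last row is derivable by (R2). To change $x_0$, use the last two rows instead.

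(R4) Define $\tau_fx$ over $Z+f$ by $[x;f{:}\,\tau_fx]$, with $\tau_f0=0$. Then each of
\[[x_0,x_1,\dots;f{:}\,x_f,\ f'{:}\,x_{f'},\dots]\ \text{ over }Z,\qquad [x_f,\tau_fx_0,\tau_fx_1,\dots;f'{:}\,\tau_fx_{f'},\dots]\ \text{ over }Z+f\]
can be derived from the other. They are the rows $0$ and $f$ of an array whose other rows are the definitions.

We can likewise define $\tau_f^{-1}y$ by $[\tau_f^{-1}y;f{:}\,y]$. By (R2) and (R4), $\tau_f$ is derivably additive and bijective when $\delta(Z)\ge2$. Applying (R4) twice to the definition of $\tau_{f'}x$ gives $\tau_f\tau_{f'}x=-\tau_{f'}\tau_fx$ for every generator $x$. So transport to a larger graph is independent of the route, up to sign. Finally, if $\delta(Z)\ge2$, then (R4), (R3) and (R4) again replace the entries $x_0,x_f$ of a relation by $x_0-\tau_f^{-1}x_f$ and $0$. Thus every such relation yields an equation
\begin{equation}\label{eq:lin}
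\textstyle\sum_i(-1)^ix_i=\sum_f\tau_f^{-1}x_f .
\end{equation}

\smallskip\noindent\emph{Step 3: Elimination.}
Each of the following operations is one stage, with one thread for each generator, relation, or entry of a relation. All graphs stay in $\cS$ by Lemmas~\ref{lem:basic}(c) and~\ref{lem:comb}.

For each relation $r$, choose a slot $f$ joining two vertices at distance two, with entry $x$. Define $x'$ by putting it in place of $x$, and exchange $r$ for $[x',x]$ by (R1). Repeat this at such a slot of $[x',x]$. Now $r$ has been replaced by two definitions and a relation $[u_r]$.

Transport every generator $x$, over $Z$ say, to $\mu Z$. Continue along the inflations of $\gamma(Z)$, passing through the unions of consecutive ones. This defines $\hat x$ over the fixed graph $\mu Z_1$. By (R1), exchange each $[u_r]$ step by step for $[\hat u_r]$.

Push each of the two definitions that replaced $r$ up to the inflation of its graph $Z$ by (R4), derive \eqref{eq:lin}, and transport it along $\gamma(Z)$. Its term coming from $x_f$ is derivably $\pm\hat x_f$. Indeed, Lemma~\ref{lem:comb} fills the loop formed by $\gamma(Z)$ and $\gamma(Z+f)$ with $O(n^2)$ triangles, and each triangle commutes up to sign after transport to the union of its three inflated graphs.

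We have now derived equations over $\mu Z_1$ expressing the $\hat u_r$ through the $\hat x$, where $x$ runs over the original generators. Expansions preserve homology, so their matrix is the boundary matrix up to signs of rows and columns. A small number of row operations of small bit length reduces it to the identity, up to one sign \cite{KB}. To perform a row operation, define $v=u+cu'$ by doubling and derive its expression. Derive $v=u$ from $[u']$, exchange $[u]$ for $[v]$, and undo the last derivation. All these moves are vertical. At the end we have the relations $[\hat x]$, where one $\hat x$ may be replaced by its negative, given by one more definition.

Undo all remaining derivations and the definitions that do not lead to some $\hat x$. Each original $x$ now occurs only at the start of a chain of definitions ending in $[\hat x]$. Collapse these chains.
\end{proof}

\begin{theorem}\label{thm:Y}
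There is a small simplicial $G$-complex $Y$ of dimension $k^{O(1)}$, with subcomplexes $Y_Z$, $Z\in\cS$, that increase with $Z$ and satisfy $gY_Z=Y_{gZ}$, such that:
\begin{compactenum}[\rm(a)]
\item The stabilizer of every simplex is a Young subgroup with blocks of size at most $\kappa$, or a $2$-closed subgroup of a conjugate of a diagonal $S_d$ with $d\le\kappa$.
\item For some vertex $y_0$, the diagram $(Y_Z)$ collapses economically to the diagram that is $y_0$ over $\cU$ and empty elsewhere.
\end{compactenum}
\end{theorem}

\begin{proof}
Perform all expansions of Proposition~\ref{prp:deform} first, and attach a free $G$-orbit of copies of them to $X$. The resulting $G$-diagram $X^+$ collapses economically to $\pt_\cU$: undo the other copies in parallel, then perform the collapses. It remains to make the spaces simplicial and the maps injective.

Fix $q>\dim X^+$ with $q=k^{O(1)}$. For a simplicial set $A$, let $R(A)$ have a cell $(I,x)$ for each nonempty $I\subset[q]$ and each $(|I|-1)$-simplex $x$ of $A$, degenerate or not. Faces are restrictions to subsets of $I$. This is a regular complex whose cells are simplices. Removing an $r$-cell $y$ with its free face $d_jy$ removes the cells given by monotone maps $I\to\{0,\dots,r\}$ that omit at most the value $j$. They collapse away: toggle in turn $i\mapsto i-1$ for $i=1,\dots,j$, then $q-i\mapsto r-i$ for $i=0,\dots,r-j-1$, and finally $j+1\mapsto j$.

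Order the pairs $(Z',c)$, $c\in R(X^+_{Z'})$, by $(Z',c)\le(Z'',c')$ if $Z'\subset Z''$ and $c$ maps to a face of $c'$. Start with the order complex of the pairs with $Z'\subset Z$. Whenever $c$ comes from $\pt_\cB$, identify the vertex $(Z',c)$ with its images under the Young subgroup whose blocks are the orbits of $\operatorname{Aut}Z'$. Let $Y_Z$ be the resulting simplicial complex and $Y=\bigcup Y_Z$. The vertices of a simplex lie in different orbits. Cells outside $\pt_\cB$ have stabilizers as in Proposition~\ref{prp:euler} or in $\cE$, and the latter are also diagonal and $2$-closed. This gives (a).

Every vertex of $Y_Z$ has a well-defined image in $R(X^+_Z)$. The \emph{carrier} of a chain is the cell of $X_Z^+$ underlying the image of its top vertex. For each elementary collapse of $X^+$, we remove the chains carried by its two cells. If a chain in $Y_Z$ has a vertex over a smaller graph, take the last such vertex and toggle its image over $Z$. This preserves carriers and leaves the barycentric subdivision of $R(X_Z^+)$. That settles vertical collapses.

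Suppose $y$ over $Z$ is collapsed with its image over $Z+f$. Use the same toggles, but keep the chains of $Y_{Z+f}$ that lie in the cylinder between a cell of $R(X^+_Z)$ carried by $y$ and its image. In those, toggle the twin over $Z$ of the first vertex over $Z+f$. The remaining chains are the same in $Y_Z$ and $Y_{Z+f}$, and collapse in direction $f$.

We end with complexes $Y^0_Z$ that are collapsible for $Z\in\cU$ and empty otherwise. Add a cone with apex $y_0$ over each nonempty $Y_Z^0$, and a free orbit of copies of these cones. Collapse the other copies onto their bases at the beginning, and this cone to $y_0$ at the end.
\end{proof}

\section{Products with cubes and non-evasiveness}

\subsection{Tournaments in general position}

Call the simplices of $Y$ \emph{nodes}, and put $J=\lceil\kappa^5\rceil$. A \emph{state} $\lambda$ assigns a \emph{level} in $\{0,\dots,J\}$ to each node, so that the support is a chain and the maximum is $J$. The unit boxes whose vertices are states form a cubical subdivision $\K$ of the barycentric subdivision of $Y$, with subcomplexes $\K_Z$. A cube \emph{involves} the nodes whose level is positive somewhere on it. Pairwise intersecting cubes have a common face, and the least vertex of that face is the coordinatewise maximum of their least vertices.

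The collapse of Theorem~\ref{thm:Y} passes to $(\K_Z)$ with the same directions. Horizontal moves subdivide cell by cell. For a vertical move of the barycentric subdivision that toggles the node $y$, push the level of $y$ up to $J$ and then push another level down to $0$.

We shall assign to each state a set of arcs $\Phi_\lambda$, and put $\Phi_C=\bigcup_{\lambda\in C}\Phi_\lambda$. Two cubes \emph{conflict} on a pair if their sets have no common arc on it. They \emph{clash} at a vertex if they conflict on at least $n^{0.9}$ pairs containing it.

\begin{lemma}\label{lem:embed}
There is an equivariant choice of sets $\Phi_\lambda$, each with at least one arc on every pair, such that:
\begin{compactenum}[\rm(a)]
\item Each $\Phi_C$ has both arcs on at most a tenth of the pairs inside any set of $\lceil n^{0.88}\rceil$ vertices.
\item Suppose $C,C'$ do not clash outside a set $T$ with $|T|\le n^{0.89}$, and $y$ has level at least $j\ge1$ throughout $C$. Then either $y$ reaches level $j$ in $C'$, or $C'$ involves $gy\ne y$ for a permutation $g$ supported in $T$.
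\end{compactenum}
In particular, cubes that clash at no more than one vertex intersect.
\end{lemma}

\begin{proof}
Let $H$ be the stabilizer of a node and $g\in G$. Call $v$ \emph{heavy} if $g$ changes the $H$-orbit of at least $n/(10\kappa^2)$ ordered pairs $(v,x)$. We claim that if fewer than $n^{0.91}$ vertices are heavy, then $g$ agrees with an element of $H$ on all other vertices. These light vertices stay in their $H$-orbits, which proves the claim for Young subgroups. In the diagonal case, take a column of light vertices, on which $g$ acts by $g_0\in S_d$. Most other columns are light and have no changed pair with it. So $g$ acts on them by $g_0$, and $g_0\in H$ by $2$-closedness. Every light vertex has an unchanged pair with the corresponding point of such a column, so it too is moved by $g_0$.

\smallskip\noindent\emph{Construction.}
A pair is \emph{flipped} by $y$ if an element of $G_y$ reverses it; at most $\kappa$ pairs at any vertex are. For one node $y$ in each orbit, give every other $G_y$-orbit of pairs an independent random orientation, a uniform \emph{threshold} in $[J]$, and a \emph{mark} with probability $1/J$. Extend equivariantly. In a state, $y$ is \emph{active} on a pair if its level is at least its threshold there. Let $\Phi_\lambda$ follow the largest active node that marks the pair. If there is none, let it follow the largest active node. If no node is active, let it contain both arcs.

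Suppose $y$ has level at least $j$ on $C$ and below $j$ on $C'$. We define test sets $\Omega$ of pairs not flipped by $y$. If $C'$ involves no other node of the orbit of $y$, take all of them. Otherwise $C'$ involves exactly one such node $z=g^{-1}y$. For a heavy vertex $v$, let $\Omega_v$ consist of the pairs at $v$ where the random variables of $y$ are not those of $z$. Then $|\Omega_v|\ge n/(20\kappa^2)$. If at least $n^{0.91}$ vertices are heavy, take $\Omega=\bigcup\Omega_v$. If not, we may assume by the claim that $g$ is supported on the heavy vertices, and we take each $\Omega_v$ separately. Call these last tests \emph{narrow}.

Let $A\subset\Omega$ consist of the pairs that $y$ marks and gives threshold $j$. We require:
\begin{compactenum}[(1)]
\item Each node marks, or gives a fixed threshold to, at most a fraction $4/J$ of the pairs at any vertex, and of the pairs inside any set as in (a).
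\item $|A|\ge|\Omega|/(2J^2)$.
\item Each node other than $y$ involved in $C$ or $C'$ marks, flips, or gives a fixed threshold to, at most $|A|/(100\kappa)$ pairs of $A$.
\item Fix a state of $C'$ and consider only its first $i$ nodes. The fraction of $A$ on which the largest active one agrees with $y$ is at most $\frac12+\frac{i}{10\kappa}$. Here pairs with no active node count one half.
\end{compactenum}
Choose the orbits of nodes in order of dimension, and impose each condition when the last orbit it depends on is chosen. Given the earlier conditions, it holds in expectation with a margin of at least $|\Omega|/\kappa^{13}$. For (3) with an earlier node this uses (1). For (4), the mean is $\frac12$ when the orbit of $y$ is chosen. Afterwards it is a convex combination of $\frac12$ and the previous value, up to the negligible flipped pairs.

Each variable affects at most $2\kappa^2$ pairs. By the bounded differences inequality, a condition at one vertex fails with probability at most $\exp(-n^{0.99})$, and any other with probability at most $\exp(-n^{1.7})$. There are at most $\exp(n\kappa^2)$ conditions in total. A narrow condition imposed at a node involves only faces of that node and a permutation with support below $n^{0.91}$. So up to symmetry at most $\exp(n^{0.92})$ of them are imposed at once. All choices can therefore be made, and (1) gives (a).

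\smallskip\noindent\emph{Separation.}
Discard from $A$ the pairs that another node of $C$ or $C'$ marks or flips, and those on which a node changes its activity within $C'$. On the rest, $\Phi_C$ has only the arc of $y$, and $\Phi_{C'}$ has only the arc of its largest active node. By (3) and (4), the cubes conflict on at least $|A|/4$ pairs. For a narrow test, this is a clash at $v$. So all heavy vertices lie in $T$, as (b) claims. Any other test gives at least $n^{1.905}$ conflicts, and hence a clash outside $T$.
\end{proof}

\subsection{Turning a collapse into a decision tree}

For a digraph $\Gamma$, let $Z(\Gamma)$ be the graph of its \emph{null} pairs, those carrying no arc. The \emph{errors} of $\Gamma$ for a cube $C$ are its arcs outside $\Phi_C$. Put $t=n^{0.86}$, and fix a set $U$ of $\lceil n^{0.88}\rceil$ vertices. Say that $\Gamma$ is
\begin{compactitem}[$\circ$]
\item \emph{$0$-close} to $C$ if its errors have all in-degrees and out-degrees at most $t$;
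\item \emph{$1$-close} if this holds when arcs inside $U$ do not count towards out-degrees;
\item \emph{$2$-close} if it holds when arcs inside $U$ do not count at all.
\end{compactitem}
Let $\cP_i$ consist of the $\Gamma$ for which $Z=Z(\Gamma)$ is connected, and either $Z\notin\cS$ or $\Gamma$ is $i$-close to a cube of $\K_Z$. The sets $\cP_0\subset\cP_1\subset\cP_2$ are closed under deleting arcs, and $\cP_0$ is invariant. If $Z(\Gamma)\in\cS$, the cubes to which $\Gamma$ is $2$-close do not clash, since $4t+|U|+\kappa<n^{0.9}$. So they have a common face.

Fix an oriented graph $Q$ with degrees $O(n^{0.85})$ such that
\begin{equation}\label{eq:Q}
\text{if $g'g^{-1}$ moves $s$ points, then $gQ$ and $g'Q$ have opposite arcs on at least $sn^{0.7}/20$ pairs.}
\end{equation}
A random $Q$, containing each arc with probability $n^{-0.15}$, will do. Indeed, a permutation moving $s$ points moves at least $s(n-2)/2$ pairs. So it violates \eqref{eq:Q} with probability $\exp(-\Omega(sn^{0.7}))$, and there are at most $n^s$ such permutations.

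\paragraph*{Switches.} A \emph{switch} is a star of $\lceil\kappa\rceil+2$ pairs inside $U$, with one arc of each pair called \emph{plus} and the other \emph{minus}. It is \emph{on} if some minus arc is present. Choose $\lceil n^{0.7}\rceil$ \emph{groups} of $\lceil n\kappa^3\rceil$ switches each, and one more such set of \emph{auxiliary} switches. Choose them to share no pair with each other or with $Q$.

The remaining pairs inside $U$ and not in $Q$ form the \emph{master switch} $S$. By Lemma~\ref{lem:embed}(a), a random choice of signs makes at least a third of its minus arcs errors for every cube. We call $S$ \emph{on} if at most $2n$ of its minus arcs are absent. In that case $\Gamma$ is not $1$-close to any cube.

For a switch $\theta$ of either kind and a set $A$ of digraphs, write $\theta A$ and $\bar\theta A$ for the parts of $A$ where $\theta$ is on and off. If $Z(\Gamma)\in\cS$ and all plus arcs of $\theta$ are absent, then $\theta$ is on.

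\begin{lemma}\label{lem:switch}
Let $A,A'$ be disjoint sets of digraphs that depend on the arcs of $\theta$ only through $Z(\Gamma)$, with $Z(\Gamma)\in\cS$ on $A$. Suppose $A$ is non-evasive after every assignment of the arcs of $\theta$, and $A'$ is non-evasive once the plus arcs of $\theta$ are absent. Then $\bar\theta A\cup A'$ is non-evasive.
\end{lemma}

\begin{proof}
Ask the plus arcs. If all are absent, only $A'$ remains. If one of them, $e$, is present, ask all arcs of $\theta$ except $\bar e$, and run the algorithm for $A$. If $\Gamma\in A$, ask $\bar e$ and stop. Otherwise skip $\bar e$.
\end{proof}

\begin{prp}\label{prp:zero}
Among the digraphs disjoint from $Q$, there is an upward closed subset $\Xi$ of $\cP_2$ such that $\cP_2\setminus\Xi$ is non-evasive. On $\Xi$, the switch $S$ is on and $Z(\Gamma)\in\cS$. Membership in $\Xi$ does not depend on a plus arc of $S$ whose reverse is present.
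\end{prp}

\begin{proof}
All digraphs in this proof are disjoint from $Q$, and ``close'' means $2$-close.

\smallskip\noindent\emph{Step 1: Scheduling.}
We reorder the collapse of $(\K_Z)$ into consecutive \emph{runs}, each assigned to a group that contains none of its directions. In a stage of the first kind, every thread avoids one of the first $\lceil\kappa\rceil$ groups, and we use each of these once. In a stage of the second kind, cut each thread into at most $n^{1.31}$ segments with at most $n^{0.7}/2$ directions. Draw $n^{1.4}$ groups at random, and each time advance all threads whose next segment avoids the group. Each thread advances with probability at least $\frac12$. By Chernoff's bound, some outcome finishes all threads and uses no group more than $n$ times. Altogether each group has at most $2n\kappa$ runs. Write the collapse as $\K^0\supset\dots\supset\K^M$.

\smallskip\noindent\emph{Step 2: A product with a cube.}
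A \emph{layer} is a set of digraphs closed under toggling one arc, its \emph{free} arc. We remove from $\cP_2$ a sequence of at most $\exp(n\kappa^2)$ layers, each upward closed in what remains.

Let $N(\K^i)$ consist of the $\Gamma$ with $Z(\Gamma)\in\cS$ that are close to a cube of $\K^i_{Z(\Gamma)}$. In such a digraph a switch has only plus arcs, only minus arcs, or both. So $r=\lceil\log_2(M+1)\rceil$ auxiliary switches define a face of $[0,1]^r$, and we use product notation to prescribe this face. An elementary collapse in one coordinate splits into layers, according to the first arc of the relevant sign in that switch. The cube collapses onto a Hamiltonian path: collapse the cells between two opposite facets to one edge, and use induction. So we can reduce $N(\K^0)$ to $N(\K^0)\times[p_0,p_M]$ for a path $p_0,\dots,p_M$.

We now pass from $N(\K^i)\times[p_i,p_M]$ to $N(\K^{i+1})\times[p_{i+1},p_M]$. Let $C$ be the cube removed, with a facet over $Z$, or over both $Z$ and $Z+f$. Call $\Gamma$ \emph{clean} for a cube if it has no errors other than arcs inside $U$ and reverses of arcs of $Q$. We disregard those errors in the next paragraph. Among the digraphs whose null graph is $Z$, or $Z+f$ in the horizontal case, define $A\subset B\subset N$ as follows. Those in $N$ are close to $C$. Those in $B$ also lie in $N(\K^{i+1})$. Those in $A$ are clean for a remaining face of $C$.

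First, $B$ collapses to $A$, one null graph at a time. Let $F(\Gamma)$ be the intersection of $C$ and the remaining cubes close to $\Gamma$. If $\Gamma\notin A$, it has a first error $e$ for $F(\Gamma)$; toggle $\bar e$. Any of these cubes that is close to $\Gamma-\bar e$ meets $F(\Gamma)$, and so its set $\Phi$ contains $\bar e$. Hence the toggle preserves $F(\Gamma)$, $e$, $A$ and $B$. In the vertical case, let $A_0$ consist of the digraphs clean for the facet $C'$ opposite to the free one. Every remaining facet meets $C'$. So toggling the reverse of the first error for $C'$ collapses both $A$ and $N$ to $A_0$. In the horizontal case put $A_0=A$. Collapse $N$ to the digraphs clean for $C$, and then to $A$ by toggling an arc on $f$. If $f$ is in $Q$, this is its only available arc. If $f$ is inside $U$, take the sign prescribed by $p_i$ if there is one, and minus otherwise. In the remaining case take an arc common to the $\Phi_F$ of all faces $F$ of $C$ for which $\Gamma$ is clean away from $f$.

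Now remove $(N\setminus B)\times(p_i,p_M]$ along the path. Over $[p_i,p_{i+1})$, remove everything outside the downward closure of $N$. Collapse $B$ to $A_0$ over the open edge, and then $N$ to $A_0$ over $p_i$. What remains over $[p_i,p_{i+1})$ is a product, which we remove.

Let $\cP_*$ be the set left at the end. The layers of a run have no free arc in the group of that run, nor among the plus arcs of $S$ or of any group. They depend on all these switches only through $Z(\Gamma)$.

\smallskip\noindent\emph{Step 3: Compressing a run.}
We show that the union of $2^j$ consecutive layers of a run splits into an upper and a lower part, using $3j$ switches of its group, so that both parts are non-evasive. They remain so after assigning any arcs other than these switches and the free arcs. Suppose the two halves have been split into $A_1,A_2,A_3,A_4$, from top to bottom. With three new switches, take as lower part
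\[\bar\theta_3\bigl(\bar\theta_2(\bar\theta_1A_1\cup A_2)\cup A_3\bigr)\cup A_4 .\]
It is downward closed in the union, and non-evasive by Lemma~\ref{lem:switch}. For the upper part, ask the minus arcs of the three switches. If one is present, skip its reverse. If none is, the upper part is empty.

\smallskip\noindent\emph{Step 4: The set $\Xi$.}
List the two parts of each run, followed by an empty set, as $A_1,A_2,\dots$. Give each $A_i$ a fresh switch $\theta_i$ from the group of its run. Put $A_0=\varnothing$ and $\theta_0=S$, and define
\[E_i=A_i\cup\theta_{i+1}A_{i+1}\cup\theta_{i+1}\theta_{i+2}A_{i+2}\cup\cdots,\qquad \Xi=\theta_0E_0 .\]
Then $\Xi$ is upward closed in $\cP_2$ and has the last two properties claimed. The set $E_i$ is non-evasive after any assignment of $\theta_i$: ask the minus arcs of $\theta_{i+1}$, and if none is present, only $A_i$ remains. Apply Lemma~\ref{lem:switch} to $\theta_0,\theta_1,\dots$ in turn, with $A=E_i$. It remains to decide $\cP_*$ when the plus arcs of all $\theta_i$ are absent.

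The members of $\cP_*$ with $Z(\Gamma)\in\cS$ are those that have $Z(\Gamma)\in\cU$, are close to the state of $y_0$, and lie over $p_M$. On each untouched pair, ask an arc whose reverse is harmless to the last two conditions. If it is present, skip that reverse. If all are absent, one unasked arc is left on every pair, and membership means $Z(\Gamma)\in\cU$, because $Q$ has degrees below $t$. This is non-evasive by Lemma~\ref{lem:match}.
\end{proof}

\subsection{The property and the algorithm}

Define
\[\cP=\cP_0\ \cup\ \bigcup_{g\in G}g\Bigl(\{\Gamma\in\cP_1:|\Gamma\cap Q|\le1\}\cup\{\Gamma\in\cP_2\setminus\Xi:\Gamma\cap Q=\varnothing\}\Bigr).\]

\begin{theorem}\label{thm:final}
The set $\cP$ is a nontrivial monotone digraph property, and it is not evasive.
\end{theorem}

\begin{proof}
It is an invariant union of downward closed sets. It contains the empty digraph and not the complete one. If $Z(\Gamma)\notin\cS$, membership depends only on $Z(\Gamma)$.

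Call $g$ a \emph{candidate} as long as at most one arc of $gQ$ is known to be present. The pairs in \eqref{eq:Q} all meet a set of $s$ vertices, so at most $s\kappa$ of them are null if $Z(\Gamma)\in\cS$. Hence such a $\Gamma$ has $|\Gamma\cap gQ|\le1$ for at most one $g$. Membership in $\cP$ is then membership in $g(\cP_2\setminus\Xi)$ if $\Gamma\cap gQ$ is empty, and in $g\cP_1$ if it is one arc. If there is no such $g$, it is membership in $\cP_0$.

Ask the arcs of $Q$ one by one. If all are absent, apply Proposition~\ref{prp:zero}. Otherwise stop at the first arc $e=(u,v)$ that is present. Whenever below a vertex turns out to have more than $\kappa$ null pairs, we skip $\bar e$.

\smallskip\noindent\emph{Step 1: Finding $g$.}
Ask both arcs on a random set of pairs of density $n^{-0.15}$ that avoids $uv$. With probability $1-\exp(-\Omega(sn^{0.55}))$, it contains more than $s\kappa+2$ of the pairs in \eqref{eq:Q}, and then $g$ and $g'$ cannot both remain candidates. So we can choose the set to work whenever $s\ge n^{0.5}$. At most $n^{2\sqrt n}$ candidates survive, and a second such set leaves at most one. Call it $g$, or let $g$ be arbitrary if none is left. Ask all arcs other than $\bar e$ on the pairs of $gQ$ and on all pairs touched so far. These pairs have degrees below $t/10$.

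For $Z(\Gamma)\in\cS$, we now know which of $\cP_0$, $g\cP_1$, $g(\cP_2\setminus\Xi)$ decides membership, except that deleting $\bar e$ may advance us by one in this list. We declare some degrees \emph{critical}: the in-degree of $u$, the out-degree of $v$, and one degree at each vertex of $gU$. The last is the in-degree if $\bar e$ decides between the second and third set, and the out-degree otherwise. Put $T=gU\cup\{u,v\}$. At most one vertex, the \emph{exceptional} one, has two critical degrees.

\smallskip\noindent\emph{Step 2: Finding a state.}
Ask all arcs with both ends outside $T$. Call a cube \emph{viable} as long as its known errors that are not inside $T$ have degrees at most $t$. Only viable cubes can witness membership, so we skip $\bar e$ if none is left. Viable cubes do not clash outside $T$. Fix one of them, $C_0$.

Let $\lambda$ be the least common vertex of some family of viable cubes. Each node of its support is positive throughout one of them. By Lemma~\ref{lem:embed}(b), it is $\pi z$ for a node $z$ of $C_0$ and a permutation $\pi$ supported in $T$. For $x\in T$, the restriction of $\Phi_\lambda$ to the pairs between $x$ and $[n]\setminus T$ is determined by the levels and the points $\pi^{-1}(x)$. So there are at most $(n(J+1))^\kappa$ possible restrictions.

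For each non-exceptional $x\in T$, ask the arcs between $x$ and $[n]\setminus T$ that count towards its critical degree. Let $I_x$ be the set of those newly found present. Choose a subset $I_x'$ of at most $n^{0.2}$ arcs that contains an error for every possible restriction having at least $t/10$ errors in $I_x$. A random choice does this. Ask all remaining arcs between $x$ and $[n]\setminus T$, except the reverses of $I_x'$.

Every touched pair is now known to be null or to carry a specific arc. So viable cubes can clash only at the exceptional vertex, and they pairwise intersect. Let $\lambda$ be their least common vertex. Suppose an arc $e'\notin\Phi_\lambda$ is present. Then $\bar e'$ lies in $\Phi_C$ for all viable $C$, so it affects neither closeness nor $Z(\Gamma)$.

\smallskip\noindent\emph{Step 3: Finding an arc to skip.}
More than $2n$ minus arcs of $gS$ lie outside $\Phi_\lambda$ and on untouched pairs. Ask them. If one is present, skip its reverse, which is irrelevant to $g\Xi$ as well. If all are absent, then $\Gamma\notin g\Xi$.

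Next ask all arcs outside $\Phi_\lambda$ on untouched pairs. If one of them is present, or if some $I_x'$ contains an arc outside $\Phi_\lambda$, skip the reverse of that arc.

Otherwise each critical degree counts fewer than $t/10$ errors for $\lambda$ from Step~1, fewer than $t/10$ from $I_x$, and possibly $\bar e$. A viable cube has no more errors than $\lambda$. So no critical degree exceeds $t$, whatever the remaining answers are. The arc $\bar e$ does not affect $Z(\Gamma)$, and both $\bar e$ and the choice of the deciding set affect only critical degrees. Skip $\bar e$.
\end{proof}

This proves Theorem~\ref{main:karp}. The construction depends on the cube of orientations over each null graph, and we know of no substitute for it in the undirected case.

\begin{problem}
Is there a nontrivial monotone property of undirected graphs that is not evasive?
\end{problem}

{\small
\begin{thebibliography}{99}\setlength{\itemsep}{0pt}
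\bibitem{AB} K. Adiprasito and B. Benedetti, Subdivisions, shellability, and collapsibility of products, \emph{Combinatorica} 37 (2017); arXiv:1202.6606.
\bibitem{ABr} G. Arone and L. Brantner, The action of Young subgroups on the partition complex, arXiv:1801.01491.
\bibitem{ADL} G. Arone, W. Dwyer and K. Lesh, Bredon homology of partition complexes, arXiv:1306.0056.
\bibitem{BBKN} L. Babai, A. Banerjee, R. Kulkarni and V. Naik, Evasiveness and the distribution of prime numbers, \emph{STACS} 2010.
\bibitem{BBLSW} E. Babson, A. Bj\"orner, S. Linusson, J. Shareshian and V. Welker, Complexes of not $i$-connected graphs, \emph{Topology} 38 (1999).
\bibitem{BS} P. Balmer and M. Schlichting, Idempotent completion of triangulated categories, \emph{J. Algebra} 236 (2001).
\bibitem{BEL} M. R. Best, P. van Emde Boas and H. W. Lenstra, Jr., A sharpened version of the Aanderaa--Rosenberg conjecture, Report ZW 30/74, Mathematisch Centrum, Amsterdam, 1974.
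\bibitem{BMZ} A. Bj\"orner, J. Matou\v sek and G. M. Ziegler, Using Brouwer's fixed point theorem, arXiv:1409.7890.
\bibitem{Bredon} G. Bredon, \emph{Equivariant Cohomology Theories}, Lecture Notes in Math. 34, 1967.
\bibitem{CR} C. Curtis and I. Reiner, \emph{Methods of Representation Theory}, Vol.~II, Wiley, 1987.
\bibitem{Dress} A. Dress, Contributions to the theory of induced representations, Lecture Notes in Math. 342, 1973.
\bibitem{KSS} J. Kahn, M. Saks and D. Sturtevant, A topological approach to evasiveness, \emph{Combinatorica} 4 (1984).
\bibitem{Kan} D. Kan, A combinatorial definition of homotopy groups, \emph{Ann. of Math.} 67 (1958).
\bibitem{KB} R. Kannan and A. Bachem, Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix, \emph{SIAM J. Comput.} 8 (1979).
\bibitem{King} V. King, A lower bound for the recognition of digraph properties, \emph{Combinatorica} 10 (1990).
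\bibitem{Lutz} F. Lutz, Examples of $\Z$-acyclic and contractible vertex-homogeneous simplicial complexes, \emph{Discrete Comput. Geom.} 27 (2002).
\bibitem{Milnor} J. Milnor, Whitehead torsion, \emph{Bull. Amer. Math. Soc.} 72 (1966).
\bibitem{Oliver} R. Oliver, Fixed-point sets of group actions on finite acyclic complexes, \emph{Comment. Math. Helv.} 50 (1975).
\bibitem{RV} R. Rivest and J. Vuillemin, On recognizing graph properties from adjacency matrices, \emph{Theoret. Comput. Sci.} 3 (1976).
\bibitem{Sha} J. Shareshian, Discrete Morse theory for complexes of $2$-connected graphs, \emph{Topology} 40 (2001).
\bibitem{SW} X. Sun and C. Wang, An $\Omega(n^{3/2})$ randomized query lower bound for monotone graph properties, arXiv:2612.06110.
\bibitem{Webb} P. Webb, A split exact sequence of Mackey functors, \emph{Comment. Math. Helv.} 66 (1991).
\bibitem{Yao} A. Yao, Monotone bipartite graph properties are evasive, \emph{SIAM J. Comput.} 17 (1988).
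\end{thebibliography}
}

\end{document}
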